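# MOTT'S LAW FOR THE EXCLUSION PROCESS OF VARIABLE-RANGE HOPPING

Claude

*Autonomous unpublished manuscript*

Variable-range hopping of electrons is described by an exclusion process in a random environment, of which the Miller–Abrahams network and the Mott random walk are mean-field approximations. We prove Mott's law for the exclusion process itself in every dimension $d\ge2$, and we identify the constant in the exponent through a new percolation threshold. When the densities of states on the two sides of the Fermi level are comparable, this constant is strictly larger than the classical one of Ambegaokar, Halperin and Langer.

## 1. Introduction

At low temperature, the electrons of a strongly disordered solid carry current by hopping between localized states. The states are modeled by the points $x$ of a random set $\xi\subset\mathbb R^d$, with i.i.d. energies $E_x$ measured from the Fermi level. A site holds at most one electron, and an electron at $x$ jumps to an empty site $y$ with rate

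$$r_{x,y}=\exp\{-|x-y|-\beta(E_y-E_x)_+\}.\tag{1.1}$$

If the law of the energies gives mass of order $E^\delta$ to $[-E,E]$, Mott's law predicts that in dimension $d\geq 2$ the conductivity satisfies

$$\log\sigma(\beta)=-(\kappa+o(1))\,\beta^{\delta/(\delta+d)},\qquad\beta\to\infty.\tag{1.2}$$

The classical derivation has two steps. Miller and Abrahams [16] neglect the correlations between occupation numbers. This leaves a resistor network, or equivalently a random walk, with conductances

$$c_{x,y}=e^{-|x-y|-\beta u(E_x,E_y)},\qquad u(E,E')=\tfrac12(|E|+|E'|+|E-E'|).\tag{1.3}$$

Ambegaokar, Halperin and Langer [4] then obtain (1.2), with a constant $\kappa_{\rm MA}$, from the percolation threshold of this network.

The second step is now well understood. Bounds of the right order for the random walk were proved in [11, 13]. Caputo and Faggionato [5] showed that an Arrhenius law, or subdiffusivity, takes over in dimension one. For Poisson sites, Faggionato [8] proved that the network obeys (1.2) with constant $\kappa_{\rm MA}$. For energies of both signs, her proof uses a crossing estimate obtained with Hartarsky [9].

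The first step has remained uncontrolled. Hydrodynamic limits are known for nearest-neighbor exclusion processes with site disorder at fixed temperature [10, 17], but we know of no proof of Mott's law for the interacting system. Physicists have long known that correlations can matter: Richards [18] found that they change the conductivity of a chain with alternating energies. In the Mott regime, however, simulations by Levin, Nguen and Shklovskii showed a correction of order one, while Agam and Aleiner [1] predicted a subleading exponential correction. We refer to [19] for an account of this debate.

Here we prove (1.2) for the exclusion process, and we show that the correlations act at *leading* order:

$$\kappa>\kappa_{\rm MA}.$$

The mechanism is the following. Charge is carried by electrons above the Fermi level and by holes below it. To send one unit of charge along a path that crosses the Fermi level several times, one must keep several excitations alive at once, and their energies add up. The cost of a path is therefore the value of a scheduling problem, which can exceed the cost of its worst edge. The constant $\kappa$ is determined by the percolation of paths of bounded cost.

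### 1.1. Model and results

Let $d\ge2$. We assume that the configurations $(\xi-z)\cap[0,1)^d$, $z\in\mathbb Z^d$, are i.i.d., and that their number of points has mean $\rho>0$ and a finite exponential moment. Given $\xi$, the energies are i.i.d. with a law $\nu$ on $[-1,1]\setminus\{0\}$ such that, for some $\delta>0$,

$$\lim_{E\searrow0}\frac{\nu(0,E]}{E^\delta}=g_+,\qquad\lim_{E\searrow0}\frac{\nu[-E,0)}{E^\delta}=g_-,\qquad g:=g_++g_-\in(0,\infty).$$

Set $p=g_+/g$. We write $\omega$ for the marked point process, and $\mathbb P,\mathbb E$ for its law and expectation.

The exclusion process with rates (1.1) is reversible for the Fermi–Dirac measure $\mu$. This is the product measure on $\{0,1\}^\xi$ with $\mu(\eta_x=1)=(1+e^{\beta E_x})^{-1}$. Let $\eta^{x,y}$ be $\eta$ with $\eta_x$ and $\eta_y$ exchanged, and put

$$\nabla_{x,y}F(\eta)=F(\eta^{x,y})-F(\eta),\qquad\mathcal D_{x,y}(F)=\mu\big[r_{x,y}\,\eta_x(1-\eta_y)(\nabla_{x,y}F)^2\big].$$

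By detailed balance, $\mathcal D_{x,y}=\mathcal D_{y,x}$. We define the conductivity in the direction of a unit vector $a$ by the usual variational form of the Green–Kubo formula [10, 17, 20], omitting a prefactor proportional to $\beta$:

$$\sigma(\beta)=\inf_f\ \frac12\,\mathbb E\Big[\sum_{x\in\xi\cap[0,1)^d}\ \sum_{y\in\xi}\mathcal D_{x,y}(\Phi_f)\Big],\qquad\Phi_f=\sum_{x\in\xi}(a\cdot x)\eta_x+\sum_{z\in\mathbb Z^d}\tau_zf.\tag{1.4}$$

Here $f(\omega,\eta)$ ranges over the bounded measurable functions that depend only on a bounded region, and $\tau_z$ is translation. The sums in $\Phi_f$ are formal, but their gradients are well defined. Allowing only functions linear in $\eta$ leads to the variational formula for the network (1.3), up to a bounded factor.

We now define the percolation problem. A *walk* is a sequence $\gamma=(x_0,\dots,x_n)$ in $\mathbb R^d$, $n\ge1$, whose interior points $x_1,\dots,x_{n-1}$ are sites. Repetitions are allowed. A *schedule* assigns distinct real times $t_1,\dots,t_n$ to the steps $x_{i-1}\to x_i$ in such a way that, for $1\le i<n$,

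$$t_i<t_{i+1}\ \text{ if }E_{x_i}>0,\qquad t_i>t_{i+1}\ \text{ if }E_{x_i}<0.$$

Thus a normally empty site receives an electron before passing it on, while a normally full site must first give one away. Let $I_i$ be the closed interval with ends $t_i,t_{i+1}$. The *load* of the schedule and the *cost* of the walk are

$$h(t)=\sum_{i=1}^{n-1}|E_{x_i}|\mathbf 1_{I_i}(t),\qquad W(\gamma)=\min_{\text{schedules}}\ \max_{1\le i\le n}\Big\{|x_i-x_{i-1}|+\max\big(h(t_i-),h(t_i+)\big)\Big\}.\tag{1.5}$$

A walk is *admissible* if $W(\gamma)\le1$. We write $A\leftrightarrow B$ if an admissible walk joins the sets $A$ and $B$. Closed balls are denoted by $B(x,r)$, and $B_r=B(0,r)$.

Let $m$ be the measure on $\mathbb R\setminus\{0\}$ with $m(0,t]=pt^\delta$ and $m[-t,0)=(1-p)t^\delta$. Let $P_\lambda$ be the law of the Poisson process on $\mathbb R^d\times\mathbb R$ with intensity $\lambda\,dx\,m(dE)$. Define

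$$\lambda_c=\lambda_c(d,\delta,p)=\inf\Big\{\lambda:\ \inf_nP_\lambda(B_1\leftrightarrow B_n^c)>0\Big\}.$$

**Theorem 1.1.** *One has $0<\lambda_c<\infty$ and, for every unit vector $a$,*

$$\lim_{\beta\to\infty}\beta^{-\delta/(\delta+d)}\log\sigma(\beta)=-\kappa,\qquad\kappa=\Big(\frac{\lambda_c}{\rho g}\Big)^{1/(\delta+d)}.$$

The *Miller–Abrahams graph* joins distinct sites $x,y$ when $|x-y|+u(E_x,E_y)\le1$. Let $\lambda_{\rm MA}$ be its percolation threshold under $P_\lambda$. The classical constant is $\kappa_{\rm MA}=(\lambda_{\rm MA}/(\rho g))^{1/(\delta+d)}$.

**Theorem 1.2.** *If $0<p<1$, then $\lambda_c>\lambda_{\rm MA}$, so that $\kappa>\kappa_{\rm MA}$. If $p\in\{0,1\}$, then $\kappa=\kappa_{\rm MA}$.*

The proof gives no useful numerical bound on the difference. We illustrate the two theorems with some examples.

*1.1.1. Poisson sites and lattices.* The assumptions cover Poisson processes, the lattice $\mathbb Z^d$ and its independent dilutions. The constant $\kappa$ depends on the law of $\xi$ only through $\rho$.

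*1.1.2. Constant density of states.* Suppose that the number of states per unit volume and unit energy tends to $N_0>0$ at the Fermi level, as in Mott's original setting. Then $\delta=1$, $p=1/2$ and, with $T=1/\beta$,

$$\sigma=\exp\{-(1+o(1))(T_0/T)^{1/(d+1)}\},\qquad T_0=\frac{\lambda_c}{2N_0}>\frac{\lambda_{\rm MA}}{2N_0}.$$

For Poisson sites and uniform energies, comparison with [8, 9] shows that the resistor network overestimates the conductivity by a factor of at least $\exp(c\beta^{1/(d+1)})$ for large $\beta$.

*1.1.3. Energies of one sign.* Here $p\in\{0,1\}$, and the theorems justify the mean-field value of the constant.

### 1.2. Overview of the following sections

Section 2 describes the two phases of the percolation problem. Section 3 proves the lower bound in Theorem 1.1 by converting schedules into sequences of hops. Section 4 proves the upper bound by decomposing an arbitrary sequence of hops into scheduled walks. Theorem 1.2 is proved in Section 5, and the Appendix contains a moving particle estimate.

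We use the Mecke formula, Russo's formula and the Poincaré and Harris–FKG inequalities for Poisson processes; see [15]. The constants $c,C$ may change from line to line, and never depend on $\beta$.

## 2. Percolation of admissible walks

### 2.1. Elementary properties

The cost has the following properties.

**(W1)** Passing to a subwalk does not increase $W$, as one sees by restricting the schedule. Reversal preserves $W$, as one sees by reversing time. All step lengths and all interior $|E_{x_i}|$ are at most $W$.

**(W2)** Moving an endpoint by $\varepsilon$ changes $W$ by at most $\varepsilon$. If every point moves by at most $\varepsilon$ and every interior energy is multiplied by a factor in $(0,1+\varepsilon]$, the new cost is at most $(1+\varepsilon)W+2\varepsilon$.

**(W3)** Suppose that $x_j=x_k$ and $I_j\cap I_k\ne\emptyset$ for interior indices $j<k$. Erase the steps $j+1,\dots,k$. The times $t_j,t_{k+1}$ are in the required order, and the interval between them lies in $I_j\cup I_k$. We therefore get a schedule with no larger load. By repeating this operation we may assume that intervals belonging to the same site are disjoint. We then call the walk *reduced*. Consecutive interior points of a reduced walk are distinct.

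**(W4)** Dividing positions and energies by $t$ divides $W$ by $t$ and maps $P_\lambda$ to $P_{\lambda t^{d+\delta}}$.

Let $W_{\rm MA}(\gamma)=\max_i\{|x_i-x_{i-1}|+u(E_{x_{i-1}},E_{x_i})\}$, where the endpoints are given energy $0$. For equal signs, $u(E,E')=\max(|E|,|E'|)$, and the intervals $I_{i-1},I_i$ lie on opposite sides of $t_i$. For opposite signs, $u(E,E')=|E|+|E'|$, and they lie on the same side. Hence

$$W\ge W_{\rm MA},\quad\text{with equality if all interior energies have the same sign.}\tag{2.1}$$

In particular, walks with steps at most $1/2$ through sites of one sign with $|E|\le1/2$ are admissible. Together with (W1) and the nontrivial phase transition of the Boolean model, this gives $0<\lambda_{\rm MA}\le\lambda_c<\infty$.

### 2.2. The subcritical phase

Put $b=d+1$ and $\theta_n(\lambda)=P_\lambda(B_b\leftrightarrow B_n^c)$, with $\theta_n=1$ for $n\le b$. By a covering argument, using $B_b$ instead of $B_1$ does not change $\lambda_c$.

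**Proposition 2.1.** *If $\lambda<\lambda_c$, then $\theta_n(\lambda)\le Ce^{-cn}$. The same holds for walks with $W_{\rm MA}\le1$ if $\lambda<\lambda_{\rm MA}$.*

For the Miller–Abrahams graph, see also [12].

*Proof.* We follow the method of Duminil-Copin, Raoufi and Tassion, which rests on two facts.

* The OSSS inequality (see [7]). If an algorithm determines an event of a product space by revealing coordinates one at a time, then the variance of its indicator is at most $\sum_z\mathrm{Rev}_z\,\mathrm{Inf}_z$. Here $\mathrm{Rev}_z$ is the probability that coordinate $z$ is revealed, and $\mathrm{Inf}_z$ is the probability that resampling it changes the indicator.
* Lemma 3.1 of [6]. Let $f_n$ be a convergent, uniformly bounded sequence of nonnegative increasing differentiable functions on a compact interval, with $f_n'\ge nf_n/\sum_{j<n}f_j$. Then there is a point of the interval below which $f_n$ decays exponentially and above which $\lim f_n>0$.

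Our coordinates are the configurations in the unit cubes $z+[0,1)^d$ that meet $B_n$. The Poincaré inequality in each cube and Russo's formula give $\sum_z\mathrm{Inf}_z\le2\lambda\theta_n'$.

Fix $b\le k\le n$ and let $S=\{x:\big||x|-k\big|\le1\}$. First reveal the cubes within distance 1 of $S$. Next, whenever an admissible walk through revealed sites leads from $S$ to a revealed site, reveal the cubes within distance 1 of that site. An admissible walk from $B_b$ to $B_n^c$ visits $S$, and by (W1) both of its halves are admissible when read from that visit. The algorithm therefore determines the event.

Again by (W1), $\mathrm{Rev}_z\le\theta_j$ with $j=\lfloor||z|-k|\rfloor-2$. Averaging over $k$ gives

$$\theta_n(1-\theta_n)\le\frac{C\lambda}{n}\Big(\sum_{j=0}^{n-1}\theta_j\Big)\theta_n',\qquad n\ge2b.$$

For $\lambda$ in a compact subinterval of $(0,\infty)$, both $1-\theta_n$ and $\theta_{2b}$ are bounded away from zero. Thus the lemma applies to $f_n=C\theta_{n+2b}$ with $C$ large. The only property of the cost that we used is (W1), which also holds for $W_{\rm MA}$. $\square$

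### 2.3. The supercritical phase

The concatenation of two admissible walks need not be admissible. We shall therefore join walks only at sites of small energy, where an electron or a hole can wait at little cost.

Fix $\varepsilon\in(0,1/10)$ and call a site a *terminal* if $|E_x|\le\varepsilon$. Let $\mathcal G_R$ be the graph in which two terminals are adjacent if they are joined by a walk with at most $R$ steps and cost at most $1+2\varepsilon$.

**Proposition 2.2.** *Let $\lambda>\lambda_c$. There exist $L,R$ such that, for all large $n$, the following event has $P_\lambda$-probability at least $1-e^{-n}$: the graph $\mathcal G_R$ contains a path from $\{x\cdot e_1\le nL/4\}$ to $\{x\cdot e_1\ge3nL/4\}$ whose vertices lie in*

$$S_n=[-4L,(n+4)L]^2\times[-4L,4L]^{d-2}.$$

*Proof.* We adapt the renormalization with sprinkling of Grimmett and Marstrand [14]. Fix $\lambda_0\in(\lambda_c,\lambda)$.

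*Step 1: A finite-size estimate.* By ergodicity, $\inf_tP_{\lambda_0}(B_\ell\leftrightarrow B_t^c)\to1$ as $\ell\to\infty$. For $|w|=t$, let $F_w$ be the event that an admissible walk inside $B_{t+1}$ joins $B_\ell$ to $B(w,t/20)$. These events are increasing, and by isotropy they have the same probability.

For large $t$, a number $N(d)$ of the balls $B(w,t/20)$ suffices to cover $B_{t+1}\setminus B_t$. By Harris–FKG, $P_{\lambda_0}(F_w^c)^{N(d)}\le1-P_{\lambda_0}(B_\ell\leftrightarrow B_t^c)$. So for every $\vartheta>0$ there is $\ell\geq d$ such that $P_{\lambda_0}(F_w)\ge1-\vartheta/2$ whenever $|w|$ is large.

Let $z,z'$ be neighbors in $\mathbb Z^2\subset\mathbb Z^d$, let $L$ be a large integer, and let $y\in\mathbb Z^d\cap B(Lz,L/4)$. Call a walk *local* if it is admissible, stays in $B(Lz,2L)$ and has at most $R$ steps. Given $L$, there are only finitely many relative positions of $y,z,z'$. We can thus choose $R$ so that in every case

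$$P_{\lambda_0}\big(\text{a local walk joins }B(y,\ell)\text{ to }G\big)\ge1-\vartheta,\qquad G:=B(Lz',L/10).\tag{2.2}$$

*Step 2: The exploration.* Let $\omega_0$ have law $P_{\lambda_0}$. To each ordered pair $(z,z')$ of neighbors in $\{0,\dots,n\}^2$ attach two *layers*. A layer is an independent Poisson process of terminals in $B(Lz,3L)$ with intensity $\frac{\lambda-\lambda_0}{400}dx\,m(dE)$. No point of space lies in the domains of more than 400 layers. Hence $\omega_0$ and all the layers can be realized inside one sample of $P_\lambda$.

A layer *covers* a set if every point of the set is within distance $\varepsilon$ of the layer. For $z$ in the left column of the square, we cover $B(Lz,\ell+1)$ with finitely many fictitious terminals. We then define good terminals and reached points recursively.

* Fictitious terminals are *good*.
* A point is *reached* if it is joined to a good terminal by a walk with at most $R$ steps, cost at most $1+\varepsilon$, and revealed interior sites.
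* A point of a revealed layer is good if it is within distance $\varepsilon$ of a reached point.

By (W2), every good terminal is connected in $\mathcal G_R$ to a fictitious one through good terminals. Suppose that a revealed layer covers a convex set containing a reached point. Then every point of this set is within distance $\varepsilon$ of a good terminal. By (W1) and (W2), a local walk through revealed sites that starts in this set consists of reached points.

We reveal $\omega_0$ one unit cube at a time, and denote by $D$ the union of the revealed cubes. Given the past, $\omega_0$ is still Poisson outside $D$. We maintain the following property:

$$\text{every cube of }D\text{ is within distance 1 of a reached point.}\tag{2.3}$$

Each *occupied* vertex $z$ will come with a ball $B(y,\ell+1)$ of reached points, where $y\in\mathbb Z^d\cap B(Lz,L/4)$. Initially the left column is occupied. As long as an untested edge leads from an occupied vertex $z$ to an unoccupied vertex $z'$, we test it as follows.

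1. Add to $D$ the cubes that meet $B(y,\ell+1)$.
2. Reveal the first layer of $(z,z')$. Let $V$ be the union of those cubes of $D$ whose concentric closed cube of side 3 is covered.
3. Repeatedly reveal the cubes within distance 1 of $V$, or of a revealed site joined to $V$ by a local walk through revealed sites.
4. Reveal the second layer. Declare $z'$ occupied if this layer covers a ball $B(y',\ell+1)$ that contains a reached point, with $y'\in\mathbb Z^d\cap B(Lz',L/4)$.

The observation on convex sets shows that (2.3) is preserved. By (W1), stage 3 discovers all local walks from $V$, and all their points are reached.

*Step 3: A test fails with conditional probability at most $1/100$.* Condition on the past up to the end of stage 1. We first look for a reached point in $B(Lz',L/8)$. If $D$ meets $G$, then (2.3) provides one.

Otherwise, let $U$ be the set of cubes of $D$ from which a local walk leads to $G$ with all its interior sites in $\omega_0$ and outside $D$. Complete the configuration outside $D$ by an independent Poisson sample inside $D$. On the event in (2.2), the last point of the walk in $D$ is an interior site, since $D\supset B(y,\ell+1)$. It has $|E|\le1$ and lies in a cube of $U$. It follows that $E[e^{-\lambda_0|U|}]\le\vartheta$, and so

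$$P(|U|\le k)\le e^{\lambda_0k}\vartheta.$$

Let $\pi>0$ be the probability that a layer covers a cube of side 3 lying well inside its domain. It does not depend on $\ell,L,R$. If $|U|>k$, then at least $k/4^d$ cubes of $U$ have independent covering events. Hence $V$ contains a cube of $U$, and a point of $G$ is reached, except with probability $(1-\pi)^{k/4^d}$. Choose $k$ to make this at most $1/300$. Then choose $\vartheta=e^{-\lambda_0k}/300$, which fixes $\ell$.

A reached point is joined to a fictitious terminal by a chain of reached points with steps at most 2. For a point of $B(Lz',L/8)$, this chain must leave $B(Lz',L/4)$. Thus there are at least $cL/\ell$ balls eligible in stage 4 at mutual distances greater than 1. The second layer covers them independently, each with a positive probability that does not depend on $L$. For $L$ large, it covers none with probability at most $1/300$.

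*Step 4: Conclusion.* If no vertex of the right column becomes occupied, then a dual path from top to bottom crosses only edges whose test failed. By Step 3 this has probability at most $n\sum_{j>n}(3/100)^j\le e^{-n}$. Otherwise a path of good terminals leads from a fictitious terminal to within distance $L$ of the hyperplane $x\cdot e_1=nL$. For large $n$, its part after the last fictitious terminal is the required path. $\square$

## 3. Proof of Theorem 1.1: Lower bound on $\sigma(\beta)$ by comparison with disjoint chains

### 3.1. Rescaling

Given $\lambda>0$, choose an integer $s=s(\beta)$ with

$$s=(1+o(1))\Big(\frac{\lambda}{\rho g}\Big)^{1/(\delta+d)}\beta^{\delta/(\delta+d)}.$$

In this section and the next, we replace each marked site $(x,E_x)$ by $(x/s,\beta E_x/s)$ without changing notation. Then

$$r_{x,y}=e^{-s(|x-y|+(E_y-E_x)_+)},\qquad\mu(\eta_x=1)=(1+e^{sE_x})^{-1}.$$

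The mean number of sites per unit volume with energy in $(0,t]$ is $\rho s^d\nu(0,st/\beta]$, which tends to $\lambda m(0,t]$. The same holds for negative energies. By the Poisson limit theorem for superpositions of independent sparse point processes, $\omega$ converges in law to $P_\lambda$ on bounded subsets of $\mathbb R^d\times\mathbb R$.

Let $\mathcal E(\Phi)$ be the mean per unit volume of $\frac12\sum_{x,y}\mathcal D_{x,y}(\Phi)$ in the new units. The infimum in (1.4) does not change if $f$ is summed over a sublattice of finite index, as one sees by averaging over translates and using convexity. Thus, for any integer $R\geq1$,

$$\hat\sigma:=s^{d-2}\sigma(\beta)=\inf_f\mathcal E(\Phi_f),\qquad\Phi_f=\sum_x(a\cdot x)\eta_x+\sum_{z\in R\mathbb Z^d}\tau_zf.$$

Theorem 1.1 follows, on letting $\lambda\to\lambda_c$, from the two bounds

$$\liminf_{\beta\to\infty}s^{-1}\log\hat\sigma\ge-1\qquad\text{if }\lambda>\lambda_c,\tag{3.1}$$

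$$\limsup_{\beta\to\infty}s^{-1}\log\hat\sigma\le-1\qquad\text{if }\lambda<\lambda_c.\tag{3.2}$$

Call a site $x$ *excited* if $\eta_x\ne\mathbf 1_{\{E_x<0\}}$. We identify a configuration with its set $A$ of excited sites, and for finite $A$ we put $H(A)=\sum_{x\in A}|E_x|$. On any finite set of sites, $\mu$ is proportional to $e^{-sH}$. A *hop* $x\to y$ requires $\eta_x=1$ and $\eta_y=0$. It changes the excitation status of both sites, and it changes $H$ by $E_y-E_x$. We write $\|\cdot\|$ for the norm in $L^2(\mu)$.

### 3.2. Moving an electron along a walk

The cost (1.5) was designed for a system in its ground state. The next lemma shows that the same cost suffices from every initial configuration.

**Lemma 3.1.** *Let $\gamma=(x_0,\dots,x_n)$ be a walk between distinct sites $x$ and $y$. Then, for every $F$,*

$$\|\nabla_{x,y}F\|^2\le n2^{n+2}\,e^{s(W(\gamma)+|E_x|+|E_y|)}\sum_{i=1}^n\mathcal D_{x_{i-1},x_i}(F).$$

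*Proof.* By (W1) we may assume that $x$ and $y$ are not interior points. Freeze the variables outside $\gamma$, and let $\eta_x=1$, $\eta_y=0$.

Suppose first that no interior site is excited. Reduce the walk by (W3), and perform its steps in the order of their times. Each interior site is then excited exactly during its intervals, which are disjoint. So every step is a legal hop, the energy of the interior sites is the load, and the final configuration is $\eta^{x,y}$.

For general $\eta$, put $z_0=x$. Given $z_j\neq y$, follow $\gamma$ from its last visit to $z_j$ until it first meets $y$ or a site excited in $\eta$, and call that site $z_{j+1}$. We obtain distinct sites $z_0,\dots,z_k=y$, joined by subwalks with unexcited interior. By the first case, an electron can be moved from $z_j$ to an empty $z_{j+1}$ while restoring that interior.

Now move each electron on $z_0,\dots,z_{k-1}$ forward to the initial position of the next one. Begin with the last electron, which goes to $y$. This produces $\eta^{x,y}$ and uses each step of $\gamma$ at most once. The sites $z_1,\dots,z_{k-1}$ were excited initially, so they never contribute more energy than they do in $\eta$. Hence a hop $\eta'\to\eta''$ of this sequence along the step $i$ satisfies

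$$|x_i-x_{i-1}|+\max(H(\eta'),H(\eta''))\le H(\eta)+W(\gamma)+|E_x|+|E_y|.$$

Equivalently, $\mu(\eta)\le e^{s(W(\gamma)+|E_x|+|E_y|)}\mu(\eta')\,r_{x_{i-1},x_i}$.

Write $\nabla_{x,y}F(\eta)$ as a telescopic sum and apply the Cauchy–Schwarz inequality. Each pair $(\eta',i)$ arises from at most $2^{n+1}$ configurations $\eta$. The case $\eta_x=0$, $\eta_y=1$ follows by reversing $\gamma$. $\square$

### 3.3. Disjoint crossings

Fix $\lambda>\lambda'>\lambda_c$ and $\varepsilon\in(0,1/10)$, and take $L,R$ from Proposition 2.2 at intensity $\lambda'$.

Partition space into cubic *cells* of side $1/k$, where $\sqrt d/k\le\varepsilon$. We choose $s$ to be a multiple of $k$, so that the configurations in different cells are independent. Partition $[-2,2]$ into finitely many *bins*. One bin is $[-\varepsilon,\varepsilon]$. The others are intervals in which all energies have the same sign and ratios at most $1+\varepsilon$. We discard the bins of $m$-measure zero.

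For each pair (cell, bin) that contains sites of $\omega$, select one of them. Let $\mathcal G^\sharp$ be the graph on the selected terminals in which two are adjacent if they are joined by a walk in $\omega$ with at most $R$ steps and cost at most $1+6\varepsilon$.

Delete each selected site independently with a small probability $t>0$. In a given cell, the indicators of the bins with a surviving site converge in law to independent Bernoulli variables with parameters

$$(1-t)\big(1-e^{-\lambda k^{-d}m(\mathrm{bin})}\big).$$

For $t$ small, these strictly exceed the corresponding parameters under $P_{\lambda'}$. There are finitely many nontrivial increasing events of these indicators, and the limiting inequality is strict for each. Stochastic domination therefore holds for large $\beta$. Coupling cell by cell, we can arrange that every pair (cell, bin) containing a point of a sample of $P_{\lambda'}$ also contains a surviving site.

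Rotate $S_n$ so that $e_1$ is mapped to $a$, and take a path as in Proposition 2.2. Cut its walks at their interior terminals, and replace each Poisson point by the corresponding surviving site. By (W2) the new costs are at most $1+6\varepsilon$.

We obtain a path of surviving vertices of $\mathcal G^\sharp$ within distance 1 of the slab, leading from $\{a\cdot x\le nL/3\}$ to $\{a\cdot x\ge2nL/3\}$. Call any such path of $\mathcal G^\sharp$, surviving or not, a *crossing*.

Let $N$ be the maximal number of vertex-disjoint crossings. We bound it by the thinning argument of [2]. By Menger's theorem, some $N$ vertices meet every crossing, and they are all deleted with probability $t^N$. Hence $\mathbb E[t^N]\le e^{-n}$, and Jensen's inequality gives $\mathbb E[N]\ge n/\log(1/t)$.

Finally, use $n^{d-2}$ well separated translates of the slab. We get $\mathcal N$ vertex-disjoint self-avoiding crossings inside $B_{Cn}$, with

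$$\mathbb E[\mathcal N]\ge cn^{d-1}.\tag{3.3}$$

### 3.4. Proof of (3.1)

As for resistor networks [8], we keep only the energy dissipated along disjoint crossings. Fix $f$ and write $\Phi=\Phi_f$. The gradients of $\sum_z\tau_zf$ are bounded by a constant depending only on $f$. Two terminals have different occupation numbers with $\mu$-probability at least $e^{-s\varepsilon}/2$. Therefore, if $n$ is large in terms of $f$, every crossing $(w_0,\dots,w_l)$ satisfies

$$cn\,e^{-s\varepsilon/2}\le\|\nabla_{w_0,w_l}\Phi\|\le e^{4s\varepsilon}\sum_{i=1}^l\|\nabla_{w_{i-1},w_i}\Phi\|.$$

The second inequality is Lemma A.1, and $c$ does not depend on $f$.

Each cell contains at most one selected terminal, so the $\mathcal N$ crossings have at most $Cn^d$ edges in total. Sum over the crossings, apply the Cauchy–Schwarz inequality, and then apply Lemma 3.1 to each edge. A given pair of sites is used by a bounded number of the corresponding walks, because their endpoints are selected terminals within distance $2R$ of that pair. Thus

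$$n^2\mathcal N^2\le Cn^de^{s(1+17\varepsilon)}\sum_{x,y\in B_{Cn}}\mathcal D_{x,y}(\Phi).$$

Taking expectations and using (3.3), we find $\mathcal E(\Phi)\ge ce^{-s(1+17\varepsilon)}$, with $c$ independent of $f$ and $\beta$. Since $\varepsilon$ is arbitrary, (3.1) follows. $\square$

## 4. Proof of Theorem 1.1: Upper bound on $\sigma(\beta)$

Fix $\lambda<\lambda_c$. We shall construct a test function $\Phi$ that is exactly conserved by all hops of low local cost. Informally, $\Phi(\eta)$ is the dipole moment of the lowest state that can be reached from $\eta$ by such hops.

### 4.1. Blocks and clusters

Partition space into *blocks* $z+[0,R)^d$, $z\in R\mathbb Z^d$, where $R$ is a large integer. A block is *bad* if an admissible walk starts in it and ends at distance at least $R$ from its starting point. By (W1), this depends only on the sites with $|E|\le1$ within distance $R$ of the block.

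Given a set $A$ of excited sites, call a block *marked* if it is bad or meets $A$. Two marked blocks are neighbors if their distance is at most $10R$. A *cluster* is the union of the blocks in a connected component.

Choose $\varepsilon>0$ with $\lambda(1+\varepsilon)^{d+\delta}<\lambda_c$. By Skorokhod's representation, we may assume that the finitely many relevant sites near a block converge to those of a sample of $P_\lambda$. The limiting energies are nonzero, so (W2) applies uniformly to all walks: for large $\beta$, admissible walks correspond to walks of cost at most $1+\varepsilon$ in the limit. By (W4) and Proposition 2.1,

$$\limsup_{\beta\to\infty}\mathbb P(\text{a given block is bad})\le CR^de^{-cR}.$$

Moreover, $\int e^{-t\beta|E|}\nu(dE)=O(\beta^{-\delta})$ for each $t>0$, and $s^d\beta^{-\delta}\to0$. Under $\mathbb P\otimes\mu$, a given block therefore contains an excited site with probability tending to zero.

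The marks form a field whose range of dependence, measured in blocks, does not depend on $R$. By the usual counting of connected sets, we can fix $R$ so that the number of blocks in a cluster has an exponential tail, uniformly for large $\beta$. From now on constants may depend on $R$.

### 4.2. World-lines

Let $H_{x,y}(A)$ be the energy of the part of $A$ within distance $3R$ of $(x+y)/2$. A hop $x\to y$ from $A$ to $A'$ is *cheap* if

$$|x-y|+\max\big(H_{x,y}(A),H_{x,y}(A')\big)\le1.\tag{4.1}$$

The reverse of a cheap hop is cheap. A *history* is a finite sequence of cheap hops starting from a finite set of excited sites. We write $A\sim B$ if a history leads from $A$ to $B$. This is an equivalence relation.

We decompose a history by regarding a hole as an electron moving backward in time, as in the Stueckelberg–Feynman picture. Let the hops occur at times $1,\dots,N$. For each site, the times in $[0,N+1]$ at which it is excited form disjoint intervals, which we call *segments*. Orient them forward in time at sites of positive energy, and backward at sites of negative energy.

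A hop $x\to y$ occurs at the final end of exactly one oriented segment at $x$, and at the initial end of exactly one oriented segment at $y$. Glue these two ends together. The segments then form disjoint oriented cycles and paths. We call the paths *lines*. Each of the two free ends of a line lies at time $0$ or $N+1$, and a line is *attached* if it has a free end at time $0$.

**Lemma 4.1.** (i) *Deleting any collection of lines and cycles from a history, together with their hops, leaves a history.*

(ii) *A line either has diameter at most $2R$, or has all its sites in bad blocks.*

*Proof.* (i) Consider a hop that is retained. The segments present at its two sites just before and just after the hop belong to its own line or cycle. So the hop remains legal. The sets of excited sites only decrease, so it remains cheap.

(ii) The sites of a line form a walk, and the times of its hops form a schedule. Segments present at the same time lie at different sites. Consider a subwalk of diameter at most $2R+1$. Its load just before or after one of its hops $x\to y$ is at most the value of $H_{x,y}$ at that time. By (4.1), this subwalk is admissible.

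Now let the line have diameter greater than $2R$, and let $x$ be any of its sites. In at least one direction, the line reaches distance $R$ from $x$. Stopping when it first does so, we obtain an admissible walk. Hence the block of $x$ is bad. $\square$

### 4.3. The test function

For finite $A$, define the dipole moment $M(A)=\sum_{x\in A}\operatorname{sgn}(E_x)\,a\cdot x$. A hop $x\to y$ changes $M$ by $a\cdot(y-x)$. Using the lexicographic order on $\mathbb R^2$, set

$$(H^*(A),M^*(A))=\min_{B\sim A}\,(H(B),M(B)),\qquad\psi(A)=M^*(A)-M(A).$$

**Lemma 4.2.** *Suppose that $A$ is finite and that its clusters are bounded. Then the minimum is attained, and*

$$\psi(A)=\sum_{\mathcal C}\psi(A\cap\mathcal C),\qquad|\psi(A\cap\mathcal C)|\le|A\cap\mathcal C|\,(\operatorname{diam}\mathcal C+4R),\tag{4.2}$$

*where $\mathcal C$ ranges over the clusters. The term $\psi(A\cap\mathcal C)$ is translation invariant, and depends on $\omega$ only within distance $2R$ of $\mathcal C$.*

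*Proof.* Take a history from $A$ to $B$, and delete everything except the attached lines. The result is a history from $A$ to a subset of $B$, and a proper subset has strictly smaller energy. It is therefore enough to consider histories made of attached lines.

By Lemma 4.1(ii), a line attached at a site of $A\cap\mathcal C$ stays within distance $2R$ of $\mathcal C$. Only finitely many final sets are then possible, so the minimum is attained. This also proves the statement on the dependence on $\omega$.

The $2R$-neighborhoods of different clusters are more than $6R$ apart. By Lemma 4.1(i), a history of attached lines splits into histories starting from the sets $A\cap\mathcal C$. Conversely, histories of attached lines starting from these sets can be run one after another. Their hops remain cheap, because (4.1) does not see the other neighborhoods. The lexicographic order is compatible with addition, so the identity in (4.2) follows.

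Finally, $\psi(A\cap\mathcal C)$ is the sum of the displacements, in direction $a$, of at most $|A\cap\mathcal C|$ lines. This gives the bound and the translation invariance. $\square$

For the infinite set $A$ of excited sites of $\eta$, define formally

$$\Phi=\sum_x(a\cdot x)\eta_x+\sum_{\mathcal C}\psi(A\cap\mathcal C).$$

Consider a hop $x\to y$ from $A$ to $A'$. Mark the blocks of $x$ and $y$ in addition, and let $U$ be the union of the one or two resulting clusters that contain them. The set $U$ is a union of clusters of $A$ and of blocks not meeting $A$, and likewise for $A'$. Nothing changes outside $U$. By (4.2),

$$\nabla_{x,y}\Phi=a\cdot(y-x)+\psi(A'\cap U)-\psi(A\cap U)=M^*(A'\cap U)-M^*(A\cap U).$$

If the hop is cheap, then $A\cap U\sim A'\cap U$. Hence

$$\nabla_{x,y}\Phi=0\qquad\text{for every cheap hop.}\tag{4.3}$$

For an arbitrary hop, (4.2) gives $|\nabla_{x,y}\Phi|\le|x-y|+Z_{x,y}$, where

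$$Z_{x,y}=C\cdot\#\{\text{sites in }U\}\cdot\#\{\text{blocks in }U\}.$$

This quantity depends on $x,y$ only through their blocks. For every $k<\infty$, the number of sites in a block has $L^k$ norm $O(s^d)$. By Hölder's inequality and the exponential tail of the clusters, the same bound holds for $Z_{x,y}$ under $\mathbb P\otimes\mu$, uniformly in the two blocks. Fix $\theta\in(0,1)$. Summing over the block of $y$, we conclude that

$$Y:=\sum_{x\in[0,R)^d}\sum_ye^{-(1-\theta)s|x-y|}(|x-y|+Z_{x,y})^2\quad\text{satisfies}\quad\|Y\|_{L^k(\mathbb P\otimes\mu)}\le C_ks^{4d}.\tag{4.4}$$

In the definition of $\Phi$, keep only the clusters with at most $j$ blocks and with $|\psi(A\cap\mathcal C)|\le j$. Assign each of them to its lexicographically first block. The truncated function then has the form $\Phi_f$, with $f$ bounded and local. Its gradients obey the same bound as those of $\Phi$, and each equals the corresponding gradient of $\Phi$ for large $j$. By (4.4) and dominated convergence, $\hat\sigma\le\mathcal E(\Phi)$.

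### 4.4. Proof of (3.2)

Let $H_0$ be the energy of the excited sites in $[-5R,5R)^d$. If a hop from $x\in[0,R)^d$ to $y$ is not cheap, then

$$|x-y|+(E_y-E_x)_++H_0>1.$$

This is trivial if $|x-y|>1$. Otherwise it holds because the maximum in (4.1) equals $H_{x,y}(A)+(E_y-E_x)_+$. For such a hop we therefore have

$$r_{x,y}\le e^{-\theta s}\,e^{\theta sH_0}\,e^{-(1-\theta)s|x-y|}.$$

By (4.3), it follows that $\hat\sigma\le e^{-\theta s}\,\mathbb E\mu[e^{\theta sH_0}Y]$.

Take $\theta'\in(\theta,1)$. The region defining $H_0$ consists of $Cs^d$ independent unit cubes of the original model, and the number of points in each has an exponential moment. Hence

$$\mathbb E\mu\big[e^{\theta'sH_0}\big]\le\mathbb E\prod_{x\in[-5R,5R)^d}\big(1+e^{-(1-\theta')s|E_x|}\big)\le(1+C\beta^{-\delta})^{Cs^d}\le C.$$

Hölder's inequality and (4.4) give $\hat\sigma\le Cs^{4d}e^{-\theta s}$. Since $\theta<1$ is arbitrary, this proves (3.2) and completes the proof of Theorem 1.1. $\square$

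## 5. Proof of Theorem 1.2

The case $p\in\{0,1\}$ follows from (2.1), so let $0<p<1$. We exhibit a local pattern that conducts in the Miller–Abrahams graph but stops every admissible walk. We then use the method of Aizenman and Grimmett [3] to show that removing these patterns raises the threshold. In this section all sites have $|E|\le1$, and edges are those of the Miller–Abrahams graph.

### 5.1. Gates

An edge $\{x,y\}$ is a *gate* if $x$ and $y$ have degree two, and each of the three edges incident to $x$ or $y$ has length greater than $0.49$ and joins sites of opposite signs with $|E|>0.19$.

**Lemma 5.1.** *In a reduced admissible walk with $n$ steps, no step $i$ with $3\le i\le n-2$ is a gate.*

*Proof.* Suppose that step $i$ is a gate. By (2.1), the steps $i-1$ and $i+1$ are edges, so the signs of $x_{i-2},x_{i-1},x_i,x_{i+1}$ alternate. Then $t_{i-1}$ and $t_{i+1}$ lie on the same side of $t_i$. Say $t_i<t_{i-1}<t_{i+1}$, the other cases being symmetric. The times just before $t_{i-1}$ belong to $I_{i-2}$, $I_{i-1}$ and $I_i$. The cost is therefore at least $0.49+3\cdot0.19>1$. $\square$

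It thus suffices to find $\lambda>\lambda_{\rm MA}$ at which the graph with its gates removed has only finite components.

We work on the torus $(\mathbb R/n\mathbb Z)^d$, $n\ge100$, and add two deterministic sites $o,o'$ of energy zero. Each unit cube carries an independent *switch*, which is on with probability $q$. An edge is *closed* if it is a gate and the switch of the cube containing its midpoint is on. All other edges are *open*.

Let $\Omega$ denote the configuration of sites and switches, and let $P$ be its law. Let $T$ be the event that an open path joins $o$ and $o'$, and put $\tau(\lambda,q)=P(T)$.

The event $T$ is decreasing in the switches. It is also increasing in the set of sites. To see this, take a self-avoiding path from $o$ to $o'$, and suppose that one of its edges is a gate after some sites have been added. The ends of this edge are interior vertices of the path and have degree two. So they have gained no neighbor, and the edge was already a gate.

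By Russo's formula, $\partial_\lambda\tau=I$ and $\partial_q\tau=-J$, where

$$I=\iint P\big(\Omega\notin T,\ \Omega+(x,E)\in T\big)\,dx\,m(dE),\qquad J=\sum_zP(\text{switch }z\text{ is pivotal}).$$

**Proposition 5.2.** *There is a constant $C$, independent of $n,o,o'$, such that $I\le CJ$ for all $\lambda\in[\lambda_{\rm MA}/2,2\lambda_{\rm MA}]$ and $q\in[1/4,3/4]$.*

### 5.2. Proof of Proposition 5.2

We may assume that $|o-o'|>1$, since otherwise $I=0$. A switch is *near* $x$ if its cube meets $B(x,40)$. When the switches near $x$ are off, modifying sites in $B(x,31)$ does not change which edges between unmodified sites are open.

For $K\in\{20,30\}$, let $\Omega^K$ be obtained from $\Omega$ by deleting the Poisson sites in $B(x,K)$ and turning off the switches near $x$. Its law has bounded density with respect to $P$. Let $\Pi_K(x)$ be the event that, in $\Omega^K$, the open components of $o$ and $o'$ are distinct and both meet $B(x,K+1)$. Put

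$$A_K=\int P(\Pi_K(x))\,dx.$$

Stopping paths at their first vertex in $B(x,31)$ shows that $\Pi_{20}(x)\subset\Pi_{30}(x)$.

*Step 1: $I\le A_{20}+CJ$.* Suppose that $\Omega\notin T$ and $\Omega+(x,E)\in T$. The new open path has a vertex in $B(x,1)$, since otherwise it would be open in $\Omega$. Its parts from $o$ and from $o'$ up to their first vertices in $B(x,21)$ are open in $\Omega^{20}$. So either $\Pi_{20}(x)$ occurs, or $\Omega^{20}\in T$.

In the second case, first delete the sites, which keeps the configuration outside $T$. Then turn off the switches one at a time. One of them is pivotal at its turn, and all intermediate laws have bounded density. Integrating over $(x,E)$ and using $m[-1,1]=1$ gives the claim.

*Step 2: $A_{30}\le CI$.* Call a site *low* if it lies in $B:=B(x,31)$ and has $|E|\le0.1$. On $\Pi_{30}(x)$, start from $\Omega^{30}$ and perform the following operations, stopping as soon as $T$ occurs.

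1. If the component of $o$ has no low site, choose one of its sites in $B$. Resample its energy from $m$, conditioned to have the same sign and modulus at most $0.1$.
2. Do the same for $o'$.
3. Fix a finite partition of $B$ into sets of positive volume and diameter at most $0.1$. In each set that contains no low Poisson site, in turn, insert one with the normalized law $dx\,m(dE)$.

These operations only add open edges. At the end all low sites are connected, so $T$ occurs at some stage.

Each intermediate sub-probability law is at most $CP$. For an insertion this is clear, since the set was empty of low Poisson sites. For operation 1, the resampled site can be recognized in the output: it is the only low site that an open path from $o$ can reach without first meeting another low site. The Mecke formula, applied once to remove the old marked point and once to insert the new one, then bounds the density by a constant. Operation 2 is treated in the same way.

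It follows that each operation produces $T$ with probability at most

$$C\int_B\int P\big(\Omega\notin T,\ \Omega+(y,E)\in T\big)\,m(dE)\,dy.$$

For a resampling, we use here that deleting the chosen site leaves the configuration outside $T$, and we sum over that site by the Mecke formula. Integrating over $x$ gives the claim.

*Step 3: Reduction to regular neighborhoods.* Fix $r_0>0$. Let $\mathrm{Reg}(x)$ be the event that every Poisson site in $B(x,30)$ has $|E|\le1-r_0$, and that all sites in this ball, including $o$ and $o'$ if present, have mutual distances at least $r_0$. Then $P(\mathrm{Reg}(x)^c)\le\epsilon(r_0)$ uniformly, where $\epsilon(r_0)\to0$ as $r_0\to0$.

The event $\Pi_{30}(x)$ is independent of $\mathrm{Reg}(x)$. Hence

$$A_{20}\le A_{\rm reg}+\epsilon(r_0)A_{30},\qquad A_{\rm reg}:=\int P\big(\Pi_{20}(x)\cap\mathrm{Reg}(x)\big)\,dx.$$

The constants in Steps 1 and 2 do not depend on $r_0$. We can therefore fix $r_0$ so small that $I\le2A_{\rm reg}+CJ$.

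*Step 4: $A_{\rm reg}\le CJ$.* Let

$$\mathcal U=\big(B(x,20)\times[-1,1]\big)\cup\big(B(x,30)\times\{1-r_0<|E|\le1\}\big).$$

Condition on the Poisson sites outside $\mathcal U$ and on the switches not near $x$. Call these sites, together with $o$ and $o'$, *old*. If the conditioning is compatible with $\Pi_{20}(x)\cap\mathrm{Reg}(x)$, then the old sites in $B(x,30)$ are $r_0$-separated. Moreover, with the near switches off, the old components of $o$ and $o'$ are distinct and contain sites $y,y'\in B(x,21)$, respectively. We shall join $y$ to $y'$ through a gate.

Among three fixed disjoint balls of radius 3 in $B(x,20)$, one contains neither $o$ nor $o'$. Place points $w_1,\dots,w_k$ with spacing $1/2$ on a segment centered at its center. Give them alternating energies $\pm0.2$. We choose $k\in\{4,5\}$ so that $w_1$ has the sign of $y$ and $w_k$ has the sign of $y'$, counting zero as positive.

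Consecutive points are adjacent, since $0.5+0.4<1$. No other pair of them is adjacent, and none is adjacent to an old site. These properties are stable under small perturbations.

Since $d\ge2$, there are disjoint polygonal arcs in $B(x,22)$, from $y$ to $w_1$ and from $y'$ to $w_k$, that avoid all the other old sites and all the other $w_i$. The set of $r_0$-separated configurations is compact. Hence the arcs can be taken of length at most $C$, and at distance at least $10r$ from each other and from those other points. Here $C$ and $r\in(0,r_0/2)$ depend only on $r_0$ and $d$, and we take $r$ small.

Along each arc choose points with spacing at most $r/2$, including its ends. Within distance $r/10$ of each chosen point, place a site that has the sign of the ends of the arc and satisfies $1-|E|\in[r,2r]$. Consecutive such sites are adjacent, and the first and last are adjacent to the ends of the arc. None of them has a neighbor at distance greater than $2r$.

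Thus the new sites touch the old ones only at $y$ and $y'$. Every route from $y$ to $y'$ through new sites uses the edge $\{w_2,w_3\}$, which is a gate. With the near switches off, $T$ occurs, and turning on the switch of this gate destroys $T$.

All the new sites lie in $\mathcal U$. Their number is bounded, and each has a fixed positive tolerance in position and energy. Since $0<p<1$, there is conditional probability at least $c>0$ that the Poisson process in $\mathcal U$ has exactly this form and that the near switches are off. Therefore

$$P\big(\Pi_{20}(x)\cap\mathrm{Reg}(x)\big)\le C\sum_{z\text{ near }x}P(\text{switch }z\text{ is pivotal}).$$

Integrating over $x$ and using Step 3 completes the proof. $\square$

### 5.3. Conclusion

By Proposition 5.2, there is $\epsilon>0$, independent of $n,o,o'$, such that $\tau$ is nonincreasing along the segment from $(\lambda_{\rm MA}-\epsilon,1/4)$ to $(\lambda_{\rm MA}+\epsilon,3/4)$. By monotonicity in $q$ and Proposition 2.1,

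$$\tau(\lambda_{\rm MA}+\epsilon,1)\le\tau(\lambda_{\rm MA}-\epsilon,0)\le Ce^{-c|o-o'|}.$$

For the last bound we used that a path from $o$ to $o'$ reaches distance $\min(|o-o'|,n/3)$ from $o$, and that the torus is Euclidean at this scale. An open path in $\mathbb R^d$ is determined by a bounded region. Letting $n\to\infty$, we get the same bound in $\mathbb R^d$.

Setting the energies of two sites to zero removes no edge and creates no gate. So the bound also holds for two added sites with arbitrary energies. By the Mecke formula, at intensity $\lambda_{\rm MA}+\epsilon$ the component of a typical site in the graph without gates has finite mean size. Lemma 5.1 now gives $\lambda_c\ge\lambda_{\rm MA}+\epsilon$. $\square$

## Appendix: A moving particle estimate

The following is a form of the moving particle lemma in [17], Lemma 5.2. We include a proof, based on the same idea of lowering the field at the two ends, because we need the dependence on $K$.

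**Lemma A.1.** *Let $w_0,\dots,w_l$ be distinct sites with $s|E_{w_i}|\le K$. Then, for every $F$,*

$$\|\nabla_{w_0,w_l}F\|\le e^{4K}\sum_{i=1}^l\|\nabla_{w_{i-1},w_i}F\|.$$

*Proof.* Write $i$ for $w_i$. Given fields $\alpha_0,\dots,\alpha_l$, let $\|\cdot\|_\alpha$ be the $L^2$ norm with unnormalized weights $\exp\sum_i\alpha_i\eta_i$, the other variables being distributed according to $\mu$. Lowering two fields by at most $t$ multiplies this norm by a factor in $[e^{-t},1]$.

If $\alpha_0=\alpha_k=\alpha_l$ with $0<k<l$, then

$$\|\nabla_{0,l}F\|_\alpha\le\|\nabla_{0,k}F\|_\alpha+\|\nabla_{k,l}F\|_\alpha.\tag{A.1}$$

Indeed, a particle is moved from $0$ to $l$ by the two hops $0\to k$ and $k\to l$. We perform them in this order if $\eta_k=0$, and in the opposite order otherwise. For each of the two hops, the map from the initial configuration to the configuration just before that hop is injective and preserves the weights. So (A.1) follows from Minkowski's inequality.

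We claim that, if $\alpha_0=\alpha_l=M$ and all fields lie in $[-K,M]$, then

$$\|\nabla_{0,l}F\|_\alpha\le e^{M+K}\sum_i\|\nabla_{i-1,i}F\|_\alpha.\tag{A.2}$$

This is clear for $l=1$. For $l\ge2$, let $M'=\alpha_k$ be the largest interior field. Lower $\alpha_0$ and $\alpha_l$ to $M'$, at the price of a factor $e^{M-M'}$. Apply (A.1), and then the induction hypothesis on $\{0,\dots,k\}$ and $\{k,\dots,l\}$, with constant $e^{M'+K}$. Restoring the two fields only increases the norms, and (A.2) follows.

Finally, start from $\alpha_i=-sE_{w_i}$, raise $\alpha_0$ and $\alpha_l$ to $K$, and apply (A.2). Lowering them again costs a factor of at most $e^{2K}$. $\square$
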